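\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Dispersive estimates in dimension two\\ under optimal decay conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave and Schr\"odinger groups in the plane for Kato class potentials $V$. If $V(x)\log(2+|x|)$ is integrable, we show that the free dispersive estimates hold on the whole absolutely continuous spectrum if and only if there is no $p$-wave resonance at zero. The logarithmic weight cannot be weakened. Away from zero energy we find the optimal decay for the Schr\"odinger estimate and prove the absence of embedded eigenvalues and resonances.
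\end{abstract}

\section{Introduction and statement of results}

Let $G_0=-\Delta$ on $L^2(\R^2)$ and let $G=G_0+V$ be the form sum, where $V$ is a real-valued potential in the Kato class:
$$\lim_{\epsilon\to0}\sup_{y}\int_{|x-y|<\epsilon}|V(x)|\log\frac1{|x-y|}\,dx=0.\eqno{(1.1)}$$
Our aim is to determine how much decay of $V$ is needed for $e^{itG}$ and $e^{it\sqrt G}$ to disperse like the free groups, first at high frequency and then at all frequencies. At high frequency we assume
$$\sup_y\int|V(x)|\langle x-y\rangle^{-1/2}dx<\infty,\eqno{(1.2)}$$
or the slightly stronger condition
$$\lim_{R\to\infty}\sup_y\int_{|x|>R}|V(x)|\langle x-y\rangle^{-1/2}dx=0.\eqno{(1.3)}$$
Fix a smooth function $\chi_1$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\chi_a=\chi_1(\cdot/a)$.

\begin{Theorem}
Assume (1.1) and (1.2). There is $a_0>0$ such that for $a\ge a_0$, $\epsilon>0$, $2\le p<\infty$ and $t\neq0$,
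$$\|e^{itG}\chi_a(G)\|_{L^1\to L^\infty}\le C|t|^{-1},\eqno{(1.4)}$$
$$\|e^{it\sqrt G}G^{-3/4-\epsilon}\chi_a(G)\|_{L^1\to L^\infty}\le C_\epsilon|t|^{-1/2},\eqno{(1.5)}$$
$$\|e^{it\sqrt G}G^{-3\alpha/4}\chi_a(G)\|_{L^{p'}\to L^p}\le C_p|t|^{-\alpha/2},\quad\alpha=1-2/p.\eqno{(1.6)}$$
If (1.3) holds, the spectrum of $G$ in $(0,\infty)$ is purely absolutely continuous and these estimates hold for every $a>0$.
\end{Theorem}

Moulin \cite{M} proved (1.4)--(1.6) for large $a$ when $\sup_y\int|V(x)||x-y|^{-1/2}dx<\infty$. That condition implies (1.1) and (1.2). It allows singularities $|x|^{-\sigma}$ only for $\sigma<3/2$, whereas (1.1) allows all $\sigma<2$. For potentials satisfying
$$|V(x)|\le C\langle x\rangle^{-\delta},\eqno{(1.7)}$$
the estimate (1.4) for every $a>0$ was obtained by Schlag \cite{S} when $\delta>2$, and (1.5) by Cardoso, Cuevas and Vodev \cite{CCV} when $\delta>3/2$. Condition (1.3) holds for $\delta>3/2$.

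To include low frequencies we assume
$$\int|V(x)|\log(2+|x|)\,dx<\infty,\eqno{(1.8)}$$
which implies (1.3). Let ${\cal N}$ be the space of bounded distributional solutions of $\Delta\phi=V\phi$. Each $\phi\in{\cal N}$ has a limit $\phi(\infty)$ at infinity (Lemma 3.2). It is called an $s$-wave resonance if $\phi(\infty)\ne0$, and a $p$-wave resonance if $\phi(\infty)=0$ and $\phi\notin L^2$. Zero is called regular if ${\cal N}=\{0\}$. Our main result is the following

\begin{Theorem}
Assume (1.1) and (1.8). The following statements are equivalent.

(i) $G$ has no $p$-wave resonance.

(ii) With $P_{ac}$ the projection onto the absolutely continuous subspace,
$$\|e^{itG}P_{ac}\|_{L^1\to L^\infty}\le C|t|^{-1},\quad t\ne0.\eqno{(1.9)}$$

(iii) For every $\psi\in C_0^\infty((0,\infty))$,
$$\|e^{it\sqrt G}\psi(h^2G)\|_{L^1\to L^\infty}\le C_\psi h^{-3/2}|t|^{-1/2},\quad h>0,\ t\ne0.\eqno{(1.10)}$$
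\end{Theorem}

In terms of (1.7), this covers every $\delta>2$, and (i) allows both an $s$-wave resonance and an eigenvalue at zero. The estimate (1.9) is proved in \cite{S} for $\delta>3$ when zero is regular. Erdo\u gan and Green \cite{EG} proved it for $\delta>4$ when there is only an $s$-wave resonance. When there is only an eigenvalue, they obtained a weighted version for $\delta>11$.

For rapidly decaying potentials, Yajima \cite{Y}, extending \cite{EGG}, showed that (i) is equivalent to the boundedness of the wave operators on all $L^p$, $1<p<\infty$. This gives $L^{p'}\to L^p$ decay, but not (1.9). For such potentials, Cheng, Miao and Yao \cite{CMY} recently proved that the wave operators are bounded on $L^1$ and $L^\infty$ if (i) holds, there is an $s$-wave resonance, and the zero eigenfunctions satisfy a moment condition. This gives (1.9) in that case.

For the wave equation, $|t|^{-1/2}$ decay when zero is regular is due to Green \cite{Gr} for $\delta>3$, and to Beceanu \cite{B} under (1.8) with the cube of the logarithm and stronger local conditions. In dimension three, the Schr\"odinger estimate for a scaling-critical class is due to Beceanu and Goldberg \cite{BG}.

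No hypothesis on positive energies is needed above because of the next result. Write $R_0^\pm(\lambda)=(G_0-\lambda^2\mp i0)^{-1}$.

\begin{Theorem}
Assume (1.1) and (1.3), and let $\lambda>0$. If $u$ is bounded and $u+R_0^\pm(\lambda)Vu=0$, then $u=0$.
\end{Theorem}

The theorems of Ionescu and Jerison \cite{IJ} and of Koch and Tataru \cite{KT} on embedded eigenvalues apply to potentials in $L^q_{loc}$, $q>1$, with suitable decay. For Kato class potentials the conclusion of Theorem 1.3 is taken as a hypothesis in \cite{B}.

Finally, both decay conditions are sharp.

\begin{Theorem}
(a) Let $W>0$ be bounded and nonincreasing on $[0,\infty)$, with $\int_1^\infty W(r)r^{1/2}dr=\infty$. There is a real $V$ with $|V(x)|\le W(|x|)$ for which (1.4) fails for every $a>0$.

(b) Let $w\ge1$ be continuous on $[0,\infty)$, with $w(r)=o(\log r)$ as $r\to\infty$. There is a bounded smooth real $V$ with $\int|V(x)|w(|x|)dx<\infty$ and ${\cal N}=\{0\}$ for which (1.9) and (1.10) fail.
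\end{Theorem}

If the integral in (a) converges, every $V$ with $|V(x)|\le W(|x|)$ satisfies (1.1) and, by rearrangement, (1.3). So (a) is the exact converse of (1.4) for decreasing radial majorants. In particular, (1.4) can fail for $\delta=3/2$.

As in \cite{G}, \cite{BG}, \cite{M} and \cite{B}, we estimate the Fourier transform of the resolvent in the spectral parameter, that is, we work in a Wiener algebra. In \cite{M} the dyadic pieces are summed using a power of the frequency, which is not available here. Instead we estimate a finite difference of the spectral density, with a step adapted to $t$, and sum over frequencies before taking any supremum in space. At low frequency, an a priori estimate for vector-valued functions replaces the resolvent expansions of \cite{JN}, \cite{S} and \cite{EG}. It uses the same moment cancellations as those papers.

The proof of Theorem 1.3 combines pointwise bounds on modified fundamental solutions, as in Sawyer \cite{Sa}, with a stepwise improvement of exponential decay, as in Froese and Herbst \cite{FH}. Our fundamental solutions are complex Gaussian averages of the Green functions of Faddeev \cite{F}. In Theorem 1.4(a) we match the sign of $V$ to the first Born term, as Goldberg and Visan \cite{GV} did in higher dimensions.

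\section{Proof of Theorem 1.1}

We use Theorem 1.3, whose proof in Section 4 does not depend on the estimates below. We write $X\lesssim Y$ for $X\le CY$, and regard $L^\infty$ as the space of bounded Borel functions. Set $k(r)=1+\log(1/r)$ for $r\le1$, $k(r)=r^{-1/2}$ for $r\ge1$, and
$$\kappa(V,\mu)=\sup_x\int k(\mu|x-y|)|V(y)|dy.$$
Splitting the integral at $|x-y|=\epsilon$, we see that $\kappa(V,\mu)$ is finite and
$$\lim_{\mu\to\infty}\kappa(V,\mu)=0,\qquad\lim_{R\to\infty}\kappa(V1_{|x|>R},\mu)=0.\eqno{(2.1)}$$
The first limit uses (1.1) and (1.2), and the second uses (1.1) and (1.3).

The operator $R_0^\pm(\lambda)$ is convolution with $R_0^\pm(\lambda,x)=\pm\frac i4H_0^\pm(\lambda|x|)=O(k(\lambda|x|))$. Let $J(\lambda)$ be convolution with $J(\lambda,x)=J_0(\lambda|x|)$, and put
$$B^\pm=(1+R_0^\pm V)^{-1}\ \hbox{ on }L^\infty,\qquad E=B^+J(B^-)^T,$$
where $T$ denotes the transpose. By (2.1), $B^\pm(\lambda)$ is given by a Neumann series for large $\lambda$.

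Under (1.3), the kernel $R_0^\pm(\lambda,x-y)V(y)$ is a limit of finite rank kernels in the norm $\sup_x\int|\cdot|\,dy$. Indeed, after discarding large $|y|$ and truncating the logarithmic singularity, we are left with $V(y)$ times a continuous function vanishing as $x\to\infty$. By Theorem 1.3 and the Fredholm alternative, $B^\pm(\lambda)$ then exists for all $\lambda>0$, and $B^\pm(\lambda)-1$ has a kernel of finite norm.

In either range of $\lambda$, the spectrum is absolutely continuous and
$$F(G)=\frac1{2\pi}\int_0^\infty F(\lambda^2)E(\lambda)\lambda\,d\lambda\eqno{(2.2)}$$
for continuous $F$ compactly supported in the corresponding energy range. To see this, note that for small ${\rm Im}\,\lambda>0$,
$$(G-\lambda^2)^{-1}-(G-\bar\lambda^2)^{-1}=B^+(\lambda)\big(R_0^+(\lambda)-R_0^-(\bar\lambda)\big)B^-(\bar\lambda)^T.$$
As ${\rm Im}\,\lambda\to0$, the kernel of the middle factor tends boundedly to $\frac i2J$. The outer factors converge in norm under (1.3), and otherwise term by term in a dominated Neumann series. Stone's formula gives (2.2).

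For a compact interval $I$, let $A(I)$ be the Banach algebra of functions $F(\lambda)=\int e^{i\lambda\tau}m(\tau)d\tau$, $\lambda\in I$, normed by the infimum of $\|m\|_{L^1}$. Multiplication by $e^{ir\lambda}$ is an isometry, and
$$\sup_I|F|\le\|F\|_{A(I)}\lesssim\sup_I|F|+|I|\sup_I|F'|.$$
Let $\mu$ run over the powers of $2$, and let $\|\cdot\|_\mu$ be the norm of $A(I_\mu)$, where $I_\mu=[\mu/4,4\mu]$. We usually omit the variable $\lambda$. Given steps $0<s_\mu\le\mu$, we write on $I_\mu$
$$\widetilde F(\lambda)=F(\lambda+s_\mu),\qquad DF=\widetilde F-F,$$
$$d_\mu(r)=(1+\mu r)^{-1/2}\min\{1,s_\mu(r+\mu^{-1})\}.$$
Theorem 1.1 will be derived from the following

\begin{prop}
Assume (1.1) and (1.2). There are $\mu_1>0$ and $C$ such that, for all $x,y$, all steps $s_\mu$ and all finitely supported sequences $c_\mu\ge0$, $\mu\ge\mu_1$,
$$\|E(x,y)\|_\mu+\|\widetilde E(x,y)\|_\mu\le C,\quad\mu\ge\mu_1,\eqno{(2.3)}$$
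$$\sum_\mu c_\mu\|DE(x,y)\|_\mu\le C\,\Sigma,\qquad\Sigma:=\sup_{r\ge0}\sum_\mu c_\mu d_\mu(r).\eqno{(2.4)}$$
Under (1.3), any $\mu_1>0$ may be taken.
\end{prop}

By a dyadic partition of unity and (2.2), we have to estimate integrals of $F(\lambda)=\varphi(\lambda/\mu)E(\lambda;x,y)$, where $\varphi$ stays in a bounded subset of $C_0^\infty([1/2,2])$. Write $F=\int e^{i\lambda\tau}m(\tau)d\tau$ on $\R$. Then $\|m\|_{L^1}\lesssim1$ by (2.3). If $s_\mu\le\mu/4$, the product rule for $D$ gives
$$\sup|DF|\le\int|e^{is_\mu\tau}-1||m(\tau)|d\tau\lesssim\|DE(x,y)\|_\mu+s_\mu/\mu.\eqno{(2.5)}$$

We begin with the wave group. If $\mu|t|\ge4\pi$, take $s_\mu=\pi/|t|$, so that $\int e^{it\lambda}DF\,d\lambda=-2\int e^{it\lambda}F\,d\lambda$. Since $d_\mu\le(s_\mu/\mu)^{1/2}$, (2.4) and (2.5) yield
$$\|e^{it\sqrt G}\varphi(\sqrt G/\mu)\|_{L^1\to L^\infty}\lesssim\mu^{3/2}|t|^{-1/2}.\eqno{(2.6)}$$
If $\mu|t|<4\pi$, (2.6) follows from the bound $O(\mu^2)$ given by (2.3). Summing (2.6) gives (1.5).

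By interpolation with $L^2$, each dyadic piece of the operator in (1.6) has norm $O(|t|^{-\alpha/2})$. For large $c$ the heat kernel of $G+c$ has a Gaussian upper bound \cite[Section B.6]{Si}. Hence Mikhlin multipliers of $G+c$ are bounded on $L^q$, $1<q<\infty$ \cite{DOS}. Random signs and Minkowski's inequality then give
$$\sum_{\mu\ge\mu_1}\|\varphi_1(\sqrt G/\mu)f\|_{L^{p'}}^2\lesssim\|f\|_{L^{p'}}^2,\qquad\varphi_1\in C_0^\infty((1/4,4)).$$
Take $\varphi_1=1$ on $[1/2,2]$ and insert this cutoff on both sides of each piece. Duality and the Cauchy--Schwarz inequality give (1.6).

For the Schr\"odinger group we must sum $\mu|\int e^{it\lambda^2}F\,d\lambda|$ over $\mu$. The terms with $\mu^2|t|<1$ are $O(\mu^2)$ and contribute $O(|t|^{-1})$. For $\mu^2|t|\ge1$, write
$$\int e^{it\lambda^2}F\,d\lambda=\int m(\tau)\zeta(\tau)d\tau,\qquad\zeta(\tau)=\int e^{it\lambda^2+i\lambda\tau}\varphi_1(\lambda/\mu)d\lambda.$$
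Van der Corput's lemma gives $|\zeta|\lesssim|t|^{-1/2}$. Outside the set $\mu|t|/4\le|\tau|\le16\mu|t|$, integration by parts gives $|\zeta|\lesssim\mu(\mu^2|t|)^{-2}$. Choose $s_\mu=(8\mu|t|)^{-1}$, so that $|e^{is_\mu\tau}-1|\gtrsim1$ on this set. By (2.5),
$$\mu|t|\,\Big|\int e^{it\lambda^2}F\,d\lambda\Big|\lesssim c_\mu\|DE(x,y)\|_\mu+(\mu^2|t|)^{-1/2},\quad c_\mu=(\mu/s_\mu)^{1/2}.\eqno{(2.7)}$$
Now $c_\mu d_\mu(r)=\min\{\sigma_\mu,\sigma_\mu^{-1}\}^{1/2}$, where $\sigma_\mu=s_\mu(r+\mu^{-1})$ satisfies $\sigma_{2\mu}\le\sigma_\mu/2$. Thus $\Sigma\lesssim1$, and (1.4) follows from (2.4) and (2.7).
\eproof

{\it Proof of Proposition 2.1.} We first record the bounds for the free kernels.

\begin{lemma}
For $x\neq0$ and $|\gamma|\le4$,
$$\|R_0^\pm(x)\|_\mu\lesssim k(\mu|x|),\qquad\mu^{-|\gamma|}\|\partial^\gamma J(x)\|_\mu\lesssim(1+\mu|x|)^{-1/2},\eqno{(2.8)}$$
$$\mu^{-|\gamma|}\|\partial^\gamma DJ(x)\|_\mu+\|DR_0^\pm(x)\|_\mu+\mu^{-1}\|\nabla DR_0^\pm(x)\|_\mu\lesssim d_\mu(|x|),\eqno{(2.9)}$$
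$$\mu^{-2}\Big\|\partial_i\partial_jDR_0^\pm(x)+\delta_{ij}\frac{D(\lambda^2)}{4\pi}\log_+\frac1{\mu|x|}\Big\|_\mu\lesssim d_\mu(|x|).\eqno{(2.10)}$$
The bounds (2.8) also hold in $A([\mu/4,5\mu])$.
\end{lemma}

{\it Proof.} For $\mu|x|\ge1$, a derivative of order $|\gamma|$ of either kernel is a sum of terms $\lambda^{|\gamma|}e^{\pm i\lambda|x|}b(\lambda|x|,x/|x|)$, with $b$ a symbol of order $-1/2$ in its first variable. When $D$ falls on the exponential it produces the factor $e^{\pm is_\mu|x|}-1$. When it falls on the rest it gains $s_\mu/\mu$. For $\mu|x|\le1$ we use $J_0(z)=1-z^2/4+\cdots$ and
$$R_0^\pm(\lambda,x)=-\frac1{2\pi}J_0(\lambda|x|)\log(\lambda|x|)+\Xi^\pm(\lambda^2|x|^2),\eqno{(2.11)}$$
where $\Xi^\pm$ is entire. Only two terms fail to be $C^2$ functions of $\mu x$. One is $-\frac1{2\pi}\log(\mu|x|)$, which $D$ annihilates. The other is $\frac{\lambda^2}{8\pi}|x|^2\log(\mu|x|)$, which accounts for the logarithm in (2.10). On all remaining terms $D$ gains $s_\mu/\mu$.
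\eproof

We claim that
$$b(x,y):=\sup_{\mu\ge\mu_1}\|(B^\pm-1)(x,y)\|_{A([\mu/4,5\mu])}\quad\hbox{satisfies}\quad\sup_x\int b(x,y)dy<\infty.\eqno{(2.12)}$$
For large $\mu_1$ this follows from (2.1) and (2.8), since the Neumann series is dominated by that of the kernel $Ck(\mu_1|x-y|)|V(y)|$.

Under (1.3), finitely many further values of $\mu$ must be treated, and we use Wiener's localization argument. For fixed $\lambda_0>0$ and $I=[\lambda_0-\eta,\lambda_0+\eta]$, the formulas in the proof of Lemma 2.2 give
$$\|R_0^\pm(x)-R_0^\pm(\lambda_0,x)\|_{A(I)}\lesssim k(|x|)\min\{1,\eta\langle x\rangle\}.$$
By (2.1), $(R_0^\pm-R_0^\pm(\lambda_0))V$ tends to zero with $\eta$ in the algebra norm $\sup_x\int\|\cdot\|_{A(I)}dy$. For small $\eta$, a Neumann series around $B^\pm(\lambda_0)$ shows that $B^\pm-1$ has finite norm on $I$. A finite partition of unity in $\lambda$ completes the proof of (2.12).

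Let $\nu_x$ be the measure $\delta_x+b(x,z)dz$. By (2.8),
$$\|E(x,y)\|_\mu+\|\widetilde E(x,y)\|_\mu\lesssim e(x,y):=\iint\langle z-z'\rangle^{-1/2}\nu_x(dz)\nu_y(dz')\lesssim1,$$
which is (2.3). Since $VB^\pm=(B^\pm)^TV$, we have $|V(x)|b(x,z)=|V(z)|b(z,x)$ almost everywhere. Hence (2.12) and (1.2) give $\int|V(x)|e(x,y)dx\lesssim1$.

The resolvent identity yields
$$DE=\widetilde B^+(DJ)(B^-)^T-\widetilde B^+(DR_0^+)VE-\big(B^-(DR_0^-)V\widetilde E^T\big)^T.\eqno{(2.13)}$$
By (2.9), the contribution of the first term to (2.4) is at most
$$C\iint\sum_\mu c_\mu d_\mu(|z-z'|)\,\nu_x(dz)\nu_y(dz')\lesssim\Sigma.$$
That of the second term is at most
$$C\iint\sum_\mu c_\mu d_\mu(|z-z'|)\,|V(z')|e(z',y)\,\nu_x(dz)dz'\lesssim\Sigma.$$
The third is estimated like the second, with $x$ and $y$ exchanged.
\eproof

\section{Proof of Theorem 1.2}

The arguments leading to (2.6) and (2.7) did not use any lower bound on $\mu$. Therefore (i) implies (ii) and (iii) once we prove the following

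\begin{prop}
Assume (1.1), (1.8) and (i). Then (2.3) and (2.4) hold with $\mu$ running over all powers of $2$.
\end{prop}

Set $\ell(x)=\log(2+|x|)$, $N(x)=-\frac1{2\pi}\log|x|$, $N_1(x)=-\frac1{2\pi}\log_+|x|$, and
$$K(x,y)=N(x-y)-N_1(x),\qquad\omega(x,y)=\ell(y)+\log_+\frac1{|x-y|}.$$
Then $|K|\lesssim\omega$, and (1.1) and (1.8) give
$$\sup_x\int\omega(x,y)|V(y)|dy<\infty,\qquad\lim_{R\to\infty}\sup_x\int_{|y|>R}\omega(x,y)|V(y)|dy=0.\eqno{(3.1)}$$
Also $K(x,y)\to0$ as $x\to\infty$, locally uniformly in $y$. As in Section 2, it follows that $KV$ is compact from $L^\infty$ into the continuous functions vanishing at infinity.

\begin{lemma}
Assume (1.1) and (1.8). The space ${\cal N}$ is finite dimensional. Every $\phi\in{\cal N}$ has a limit at infinity and satisfies
$$\int V\phi=0,\qquad\phi+N*(V\phi)=\phi(\infty).\eqno{(3.2)}$$
If $\phi(\infty)=0$, then $|\phi|\lesssim\langle x\rangle^{-1}$. If $\phi\in L^2$, then $\int xV\phi=0$ and $|\phi|\lesssim\langle x\rangle^{-2}$. Moreover, the negative spectrum of $G$ is finite.
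\end{lemma}

{\it Proof.} The function $\phi+N*(V\phi)=\phi+KV\phi+N_1\int V\phi$ is harmonic and $O(\ell)$, hence constant. This proves (3.2), and the compactness of $KV$ gives $\dim{\cal N}<\infty$.

Let $\phi(\infty)=0$. For $|x|\ge1$ put $T_1=\log|x-y|-\log|x|$ and $T_2=T_1+x\cdot y/|x|^2$. With $\theta=|y|/|x|$, Taylor's formula for $\theta\le1/2$ and the bound $|K|\lesssim\omega$ for $\theta\ge1/2$ give
$$|T_j(x,y)|\lesssim\omega(x,y)\,\theta^{j-1}\min\{1,\theta\},\quad j=1,2.$$
Suppose that $2\pi\phi=T_jV\phi$ and that $|x|^{j-1}\phi$ is bounded. The weight $w_n(x)=|x|^{j-1}\min\{|x|,n\}$ satisfies $w_n(x)|T_j(x,y)|\lesssim\omega(x,y)w_n(y)$. By (3.1), for $R$ large and independent of $n$,
$$\sup_{|x|>R}w_n|\phi|\le\tfrac12\sup_{|x|>R}w_n|\phi|+C.$$
Letting $n\to\infty$, we find that $|x|^j\phi$ is bounded. This applies with $j=1$ by (3.2). Then $T_2V\phi=o(|x|^{-1})$ by (3.1), and so
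$$2\pi\phi(x)=-\frac x{|x|^2}\cdot\int yV\phi\,dy+o(|x|^{-1}).$$
If $\phi\in L^2$, the first moment must vanish, and the argument applies with $j=2$.

For $0<\mu<1$, the kernel of $(G_0+\mu^2)^{-1}$ is $\frac1{2\pi}\log_+\frac1{\mu|x-y|}+O(1)$. Put $r(x)=(\frac1{2\pi}\log\frac1\mu+N_1(x))_+$ and subtract the rank two kernel $r(x)+r(y)-r(0)$. The remainder is $O(\omega(x,y))$ uniformly in $\mu$. By symmetry it is bounded by
$$C_\epsilon\ell(x)^{1/2}\ell(y)^{1/2}+C\log_+\frac\epsilon{|x-y|}.$$
After multiplication by $|V|^{1/2}$ on both sides, the first term is Hilbert--Schmidt. The second has norm at most $1/2$ for small $\epsilon$, by Schur's test. The Birman--Schwinger principle now bounds the number of eigenvalues below $-\mu^2$ uniformly in $\mu$.
\eproof

In particular, $P_{ac}=1_{(0,\infty)}(G)$ by Theorem 1.1.

Let ${\cal D}$ be a finite set of dyadic numbers $\mu\le\mu_0$, and write $\Lambda=\log(1/\mu)$. Let $Z$ be the direct sum of the spaces $A(I_\mu)$, $\mu\in{\cal D}$, with norm $\sum\|\cdot\|_\mu$. For $f=(f_\mu)\in C^2(\R^2;Z)$ set
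$$[f]=\sup_x\sum_\mu\Big(\|f_\mu(x)\|_\mu+\frac{\|\nabla f_\mu(x)\|_\mu}\mu+\frac{\|\nabla^2f_\mu(x)\|_\mu}{\mu^2\ell(x)}\Big).$$
The main step is the following

\begin{lemma}
Under the assumptions of Proposition 3.1, there are $\mu_0>0$ and $C$, independent of ${\cal D}$, such that $u=B^\pm f$ satisfies
$$\sup_x\|u(x)\|_Z+\sum_\mu\Lambda\Big\|\int Vu_\mu\Big\|_\mu\le C[f].\eqno{(3.3)}$$
The same holds for $u=\widetilde B^\pm f$, uniformly in the steps $s_\mu$.
\end{lemma}

{\it Proof of Proposition 3.1.} By Proposition 2.1, only $\mu\le\mu_0$ need be considered. Fix $y$ and put $f(z)=(B^-J(z-\cdot))(y)$, so that $E(\cdot,y)=B^+f$. Derivatives in $z$ commute with $B^-$. Thus (2.8) and Lemma 3.3, with ${\cal D}=\{\mu\}$, give $[f]\lesssim1$. A second application of the lemma gives
$$\|E(x,y)\|_\mu+\Lambda\Big\|\int V(z)E(z,y)dz\Big\|_\mu\lesssim1.\eqno{(3.4)}$$
The same holds for $\widetilde E$ and $\widetilde E^T$. This proves (2.3). The same two steps, applied to the family $(c_\mu DJ)$ and using (2.9), bound the first term of (2.13) by $C\Sigma$.

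For the second term, take $f_\mu=c_\mu(DR_0^+)*(VE(\cdot,y))$. By Lemma 3.3 it suffices to show that $[f]\lesssim\Sigma$. Since $V\in L^1$, this follows from (2.9), (2.10) and (3.4), except for the contribution of the logarithm in (2.10). For that term we use
$$\Big|\log_+\frac1{\mu|x-z|}-\Lambda\Big|\le\big|\log|x-z|\big|\lesssim\ell(x)+\omega(x,z).$$
Together with (3.1) and (3.4), this gives
$$\Big\|\int\log_+\frac1{\mu|x-z|}\,V(z)E(z,y)dz\Big\|_\mu\lesssim\ell(x).$$
Its contribution to $[f]$ is therefore at most $C\sum c_\mu s_\mu/\mu=C\sum c_\mu d_\mu(0)\le C\Sigma$. The third term of (2.13) is treated in the same way.
\eproof

{\it Proof of Lemma 3.3.} We drop the sign $\pm$. All the estimates below hold on any subinterval of $[\mu/4,5\mu]$, so they also cover $\widetilde B$. Write
$$R_0(\lambda,x)=g(\lambda)+N(x)+Q(\lambda,x),\qquad g(\lambda)=-\frac1{2\pi}\log\lambda+\Xi(0).$$
For small $\mu_0$ we have $\|g\|_\mu\lesssim\Lambda$ and $\|1/g\|_\mu\lesssim1/\Lambda$. By (2.11) and the large argument asymptotics, $Q$ is even in $x$, $Q(0)=0$, $\|\nabla Q\|_\mu\lesssim\mu$, and $\|Q(x)-\frac1{2\pi}\log(1+\mu|x|)\|_\mu\lesssim1$. Hence
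$$\|Q(y)\|_\mu+\|Q(x-y)-Q(x)\|_\mu\lesssim\log(1+\mu|y|).\eqno{(3.5)}$$
Taking one more term in (2.11), we get, with $\Phi(x)=\frac1{8\pi}|x|^2\log|x|$ and a constant $C_0$,
$$\lambda^{-2}Q=\Phi+(C_0-g/4)|x|^2+S,\qquad\|\nabla^2S(x)\|_\mu\lesssim\log(1+\mu|x|).\eqno{(3.6)}$$

Put $q=(N_1+Q)/g$. Then $\|q(x)\|_\mu\lesssim\min\{1,\ell(x)/\Lambda\}$; for $\mu|x|\ge1$ we use $q=R_0/g-1$. Also
$$R_0(x-y)=g\,(1+q(x))+K(x,y)+Q(x-y)-Q(x).$$
Define
$$\beta=g\int Vu,\qquad w=u+\beta q,\qquad X=\sup_x\|u(x)\|_Z+\|\beta\|_Z.$$
The number $X$ is finite by (2.12), and we must show that $X\lesssim[f]$. We write $o(X)$ for any quantity whose norm is at most $\epsilon(\mu_0)X$, uniformly in $x$, ${\cal D}$ and $f$, where $\epsilon(\mu_0)\to0$ as $\mu_0\to0$.

By (3.1) and the bound on $q$,
$$\int\omega(x,y)|V(y)|\,\|w(y)-u(y)\|_Zdy=o(X).\eqno{(3.7)}$$
Moreover, $\int|V(y)|\log(1+\mu_0|y|)dy\to0$ as $\mu_0\to0$. So the equation $u+R_0Vu=f$ and (3.5) give
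$$w+KVw+\beta=f+o(X),\qquad\int Vw=o(X).\eqno{(3.8)}$$

We need one more equation for each element of a basis of ${\cal N}$. Pair the equation for $u$ with $V\phi$, where $\phi\in{\cal N}$. By (3.2),
$$\int V\phi f=\phi(\infty)\int Vu+\iint Q(x-y)(V\phi)(x)(Vu)(y)dxdy.\eqno{(3.9)}$$

Suppose first that there is $\phi_0\in{\cal N}$ with $\phi_0(\infty)=1$. Since $\int V\phi_0=0$, the double integral for $\phi=\phi_0$ equals
$$\int QV\phi_0\int Vu+\iint\big(Q(x-y)-Q(x)-Q(y)\big)(V\phi_0)(x)(Vu)(y)dxdy.$$
By (3.5), the last kernel has norm at most $C\log(1+\mu\min\{|x|,|y|\})$. If $|y|\ge\mu^{-1/2}$ then $\Lambda\le2\ell(y)$, and otherwise $\Lambda\log(1+\mu|y|)\lesssim\mu^{1/4}$. Therefore
$$\Lambda\|Q(x-y)-Q(x)-Q(y)\|_\mu\lesssim\ell(y)\log(1+\mu_0|x|)+\mu_0^{1/4}.$$
Multiplying (3.9) by $g$, we obtain
$$L_0(w,\beta):=\beta=g\int V\phi_0\,(f-f(0))+o(X).\eqno{(3.10)}$$
The first term on the right has norm $O([f])$, because $\sum_\mu\Lambda\|f_\mu(x)-f_\mu(0)\|_\mu\lesssim\ell(x)[f]$. Indeed, $\Lambda\le2\ell(x)$ if $|x|\ge\mu^{-1/2}$. Otherwise $\Lambda\mu|x|\lesssim1$, and we integrate $\nabla f_\mu$ along the segment from $0$ to $x$. If there is no $s$-wave resonance, we omit $L_0$.

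Next, let $\phi_1,\dots,\phi_n$ be a real basis of $\{\phi\in{\cal N}:\phi(\infty)=0\}$. By (i) and Lemma 3.2, $|\phi_j|\lesssim\langle x\rangle^{-2}$, and the moments of $V\phi_j$ of order zero and one vanish. Taylor's formula gives
$$\int V\phi_jF=\int\!\!\int_0^1(1-\sigma)(V\phi_j)(x)\,\big\langle\nabla^2F(\sigma x)x,x\big\rangle\,d\sigma dx.\eqno{(3.11)}$$
We apply this to $F=f$, to $F=\Phi(\cdot-y)$ and to $F=S(\cdot-y)$. The first choice gives $\|\lambda^{-2}\int V\phi_jf\|_Z\lesssim[f]$. The second shows that $\Phi_j=\Phi*(V\phi_j)$ satisfies $|\Phi_j|\lesssim\ell$, because
$$\int_0^1\big|\log|\sigma x-y|\big|d\sigma\lesssim\ell(x)+\ell(y)+\log_+(1/|x|).$$
The third shows that $S$ contributes $o(X)$ when (3.6) is inserted in (3.9). Finally, $\int|x-y|^2(V\phi_j)(x)dx$ is a constant $m_j$. Using also (3.7), we arrive at
$$L_j(w,\beta):=\int\Phi_jVw-\frac{m_j}4\beta=\lambda^{-2}\int V\phi_jf+o(X).\eqno{(3.12)}$$

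We claim that for all scalar $w\in L^\infty$ and $\beta\in{\bf C}$,
$$\|w\|_\infty+|\beta|\lesssim\|w+KVw+\beta\|_\infty+\Big|\int Vw\Big|+\sum_j|L_j(w,\beta)|.\eqno{(3.13)}$$
The map $(w,\beta)\mapsto(w+KVw+\beta,\int Vw)$ is a compact perturbation of the identity. Its kernel consists of the pairs $(\phi,-\phi(\infty))$ with $\phi\in{\cal N}$. It therefore suffices to show that $\phi=0$ whenever all the $L_j$ vanish on such a pair.

In that case $\phi(\infty)=0$, either because of $L_0$ or because there is no $s$-wave resonance. Since $\Delta\Phi=-N+\frac1{2\pi}$, (3.2) gives $\Delta\Phi_j=\phi_j$. Hence
$$0=L_j(\phi,0)=\int\Phi_j\Delta\phi=\int\phi_j\phi,\quad j=1,\dots,n,$$
and so $\phi=0$. To justify the integration by parts, cut off $\Phi_j$ at $|x|\sim R$. There $|\Phi_j|+R|\nabla\Phi_j|\lesssim\log R$ by interior estimates, and $|\phi|\lesssim R^{-2}$, so the error is $O(R^{-2}\log R)$. This proves (3.13).

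The operators in (3.13) do not depend on $\lambda$. Composing with linear functionals of norm one on $Z$, we see that (3.13) holds for $Z$-valued $w$ and $\beta$ with the same constant. Now (3.8), (3.10) and (3.12) give
$$X\lesssim\sup_x\|w(x)\|_Z+\|\beta\|_Z\lesssim[f]+\epsilon(\mu_0)X.$$
For small $\mu_0$ this implies (3.3).
\eproof

It remains to show that each of (ii) and (iii) implies (i). Let $\Pi_\mu=1_{[\mu^2,4\mu^2)}(G)$. Whenever $P_{ac}=1_{(0,\infty)}(G)$, either estimate implies
$$\|\Pi_\mu f\|_{L^2}\lesssim\mu\|f\|_{L^1},\quad\mu>0.\eqno{(3.14)}$$
To derive this from (1.9), take an odd $\Psi\in C_0^\infty(\R)$ with $\Psi\ge0$ on $(0,\infty)$ and $\Psi=1$ on $[1,4]$. Then $\widehat\Psi(0)=0$, and Fourier inversion gives
$$\|\Psi(G/\mu^2)P_{ac}\|_{L^1\to L^\infty}\lesssim\mu^2\int|\widehat\Psi(t)|\,\frac{dt}{|t|}\lesssim\mu^2.$$
Since $\Pi_\mu\le\Psi(G/\mu^2)P_{ac}$, (3.14) follows. To derive it from (1.10), take $h=1/\mu$, $t=h/4$, and $\psi\ge0$ supported in $[1/2,5]$ and equal to $1$ on $[1,4]$. Then $\Pi_\mu\le C\cos(t\sqrt G)\psi(h^2G)$.

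Let $\phi\in{\cal N}$ with $\phi(\infty)=0$, and put $\phi_R=(1-\chi_R(|x|))\phi$. Since $|\phi|\lesssim\langle x\rangle^{-1}$ and $V\in L^1$, Caccioppoli's inequality gives $\int_{R<|x|<2R}|\nabla\phi|^2\lesssim R^{-2}$. Consequently
$$\|\phi_R\|_{L^2}\lesssim(\log R)^{1/2},\qquad\|G\phi_R\|_{L^2}\lesssim R^{-2}.$$
For a fixed $f\in C_0^\infty$, (3.14) gives
$$|\langle f,P_{ac}\phi_R\rangle|\lesssim\sum_\mu\mu\min\{(\log R)^{1/2},\mu^{-2}R^{-2}\}\to0\quad\hbox{as }R\to\infty.$$
The negative spectral part of $\phi_R$ is $O(R^{-2})$ in $L^2$, because the negative spectrum is finite. Eigenfunctions of $G$ are bounded \cite{Si}, so by Lemma 3.2 the kernel of $G$ has a finite real orthonormal basis of functions $e_j=O(\langle x\rangle^{-2})$. Letting $R\to\infty$, we conclude that $\phi=\sum_je_j\int e_j\phi$. Thus $\phi\in L^2$, which proves (i).
\eproof

\section{Proof of Theorem 1.3}

By scaling and conjugation we may take $\lambda=1$ and the sign $+$. The bounded weights $w_n=\min\{\langle x\rangle^{1/2},n\}$ satisfy
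$$w_n(x)k(|x-y|)\lesssim\big(k(|x-y|)+\langle y\rangle^{-1/2}\big)w_n(y),$$
as one sees by distinguishing whether $\langle x\rangle\le4\langle y\rangle$. Multiply $u=-R_0^+Vu$ by $w_n$, absorb the region $|y|>R$ using (2.1), and let $n\to\infty$. We obtain $|u|\lesssim\langle x\rangle^{-1/2}$, and hence $f=Vu\in L^1$.

The number $\langle R_0^+f,f\rangle=-\int V|u|^2$ is real. Its imaginary part is a positive multiple of $\int_{|\xi|=1}|\widehat f|^2$. Therefore
$$\widehat f=0\ \hbox{ on }\{|\xi|=1\},\qquad u=\tfrac14Y_0(|\cdot|)*f.\eqno{(4.1)}$$
These properties pass to the real and imaginary parts of $u$, so we may assume that $u$ is real.

For $\rho>0$ define the entire function of $\theta$
$$\Gamma(\rho,\theta)=\int_\theta^{i\infty}e^{i\rho\sin\theta'}d\theta',$$
where the path ends along the positive imaginary axis. It satisfies $\Gamma(\rho,\theta+2\pi)=\Gamma(\rho,\theta)-2\pi J_0(\rho)$.

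\begin{lemma}
For $|\alpha|\le\pi$ and $b\ge0$,
$$|\Gamma(\rho,\alpha+ib)|\le Ck(\rho\cosh b)\,e^{-\rho\cos\alpha\sinh b}.\eqno{(4.2)}$$
\end{lemma}

{\it Proof.} Integrate horizontally to $ib$ and then vertically. On the horizontal segment the integrand is $e^{i\rho\cosh b\sin\alpha'}e^{-\rho\sinh b\cos\alpha'}$. The second factor is monotone and is largest at $\alpha'=\alpha$. By van der Corput's lemma, integrals of the first factor over subintervals of $[-\pi,\pi]$ are $O(\langle\rho\cosh b\rangle^{-1/2})$. This gives the bound for the horizontal part. For the vertical part, use $\sinh(b+s)\ge\sinh b+\cosh b\sinh s$ and $\int_0^\infty e^{-r\sinh s}ds\lesssim k(r)$.
\eproof

Fix $x$, and rotate the coordinates so that $x=(|x|,0)$. Write $x-y=\rho(\cos\sigma,\sin\sigma)$ with $|\sigma|\le\pi$. For real $\theta$, the function $e_\theta(y)=e^{i\rho\sin(\theta-\sigma)}$ is a plane wave in $y$ of unit frequency. So $\int e_\theta f=0$ by (4.1). The classical formula
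$$Y_0(\rho)=\frac1\pi\int_0^\pi\sin(\rho\sin\theta)d\theta-\frac2\pi\int_0^\infty e^{-\rho\sinh s}ds$$
and the definition of $\Gamma$ give
$${\rm Im}\,\Gamma(\rho,-\sigma)=-\frac\pi2Y_0(\rho)+\frac12{\rm Im}\int_0^\pi e_\theta\,d\theta,$$
$$\Gamma(\rho,\theta-\sigma)=\Gamma(\rho,-\sigma)-\int_0^\theta e_{\theta'}d\theta'.\eqno{(4.3)}$$
For $n\ge1$ and $b_*\ge0$ set
$$M(x,y)=(n/\pi)^{1/2}\int_\R e^{-n(\theta-ib_*)^2}\Gamma(\rho,\theta-\sigma)d\theta.$$
The Gaussian factor has integral one. Hence (4.1) and (4.3) imply
$$-2\pi u(x)={\rm Im}\int M(x,y)f(y)dy.\eqno{(4.4)}$$

We claim that for every $b\ge0$ with $|x|\sinh b\le n$,
$$|M(x,y)|\le Ck(\rho)\exp\big((|y|-|x|)\sinh b+n(b-b_*)^2\big),\eqno{(4.5)}$$
with an absolute constant $C$. Shift the contour to $\theta=\alpha+ib$, $\alpha\in\R$. We have
$$-\rho\cos(\alpha-\sigma)\le|y|-|x|\cos\alpha\le P:=|y|-|x|+|x|\alpha^2/2.$$
If $|\alpha-\sigma|>\pi$, then $P\ge0$. This is clear when $|y|\ge|x|$. Otherwise $|\sigma|<\pi/2$, which forces $|\alpha|>\pi/2>\sqrt2$. Thus (4.2) and the formula for $\Gamma(\rho,\theta+2\pi)$ give, for all real $\alpha$,
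$$|\Gamma(\rho,\alpha-\sigma+ib)|\lesssim(1+|\alpha|)k(\rho)e^{P\sinh b}.$$
Since $|x|\sinh b\le n$, integration against the Gaussian gives (4.5).

Suppose now that $e^{|x|\sinh b_0}u$ is bounded for some $b_0\ge0$, as is the case for $b_0=0$. We show that the same holds for $b_1=b_0+1/3$. For $L\ge1$ put
$$\varphi_L(r)=\min_{b_0\le b\le b_1}\big(r\sinh b+L(b_1-b)^2\big).$$
Then $e^{\varphi_L(|x|)}u$ is bounded, and $\varphi_L(r)$ increases to $r\sinh b_1$ as $L\to\infty$.

Given $x$, let $b_*$ be the minimizer of $H(b)=|x|\sinh b+L(b_1-b)^2$ on $[b_0,b_1]$, and take $n=\max\{L,\frac32|x|\cosh b_0\}$. Since $e^{1/3}<3/2$, we have $n\ge|x|\sinh b_1$. Furthermore,
$$H(b)\ge\varphi_L(|x|)+n(b-b_*)^2,\quad b_0\le b\le b_1.$$
If $n=L$, this follows from $H''\ge2L$. If $n>L$, then $H'(b_0)=\frac23(n-L)>0$, so $b_*=b_0$. In that case we also use $H'(b_0)(b-b_0)\ge(n-L)(b-b_0)^2$.

Insert this inequality in (4.5) and minimize over $b\in[b_0,b_1]$. The result is
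$$|M(x,y)|\le Ck(|x-y|)\,e^{\varphi_L(|y|)-\varphi_L(|x|)}.$$
By (4.4), the number $X_L=\sup_xe^{\varphi_L(|x|)}|u(x)|$ satisfies
$$X_L\le C\kappa(V1_{|y|>R},1)X_L+C\kappa(V,1)e^{R\sinh b_1}\|u\|_\infty.$$
For large $R$ the first term is absorbed. Letting $L\to\infty$ completes the induction step.

Thus $u$ decays faster than any exponential. The function $\theta\mapsto\int e_\theta f$ is then entire, so it vanishes identically. Return to a fixed coordinate system, and apply (4.3) with $\theta=ib$ together with (4.2). This gives
$$|u(x)|\lesssim\int k(|x-y|\cosh b)\,e^{-(x_1-y_1)\sinh b}|V(y)u(y)|dy.$$
Hence $\|e^{x_1\sinh b}u\|_\infty\le C\kappa(V,\cosh b)\|e^{x_1\sinh b}u\|_\infty$. For large $b$, (2.1) forces $u=0$.
\eproof

\section{Proof of Theorem 1.4}

{\it Proof of (a).} We may assume that $W(r)\le\langle r\rangle^{-3/2}$. Indeed, by monotonicity the integral still diverges for the minimum of these two functions.

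We use the following facts from short range scattering theory \cite[Chapter XIV]{H}. Let ${\cal B}$ be the space with norm $\sum_{i\ge0}2^{i/2}\|f\|_{L^2(\Omega_i)}$, where $\Omega_0$ is the unit disc and $\Omega_i=\{2^{i-1}<|x|<2^i\}$. The Fourier transform restricts boundedly from ${\cal B}$ to $L^2$ of circles, and $R_0^+(\lambda)$ is bounded from ${\cal B}$ to ${\cal B}^*$. If $V$ is real and $\langle x\rangle^{5/4}V\in L^\infty$, then $1+VR_0^+(\lambda)$ is invertible on ${\cal B}$. These bounds are locally uniform in $\lambda>0$. The wave operators are complete, and for one of them, denoted $\Omega$,
$${\cal F}_Vf(\xi):={\cal F}\big[(1+VR_0^+(|\xi|))^{-1}f\big](\xi)={\cal F}(\Omega^*f)(\xi),\quad f\in{\cal B},$$
where ${\cal F}$ is the Fourier transform. By the resolvent identity, ${\cal F}_Vf\in L^2_{loc}(\R^2\setminus0)$ depends continuously on $V$ in the norm $\|\langle x\rangle^{5/4}V\|_\infty$.

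Let $f$ be the indicator function of the unit disc. As $t$ tends to the appropriate one of $\pm\infty$, completeness and the asymptotics of the free group show that $|t\,(e^{-itG}\chi_a(G)f)(2t\xi)|$ converges in $L^2(d\xi)$ to a constant multiple of $|\chi_a(|\xi|^2){\cal F}_Vf(\xi)|$. So (1.4) implies that ${\cal F}_Vf$ is essentially bounded for large $|\xi|$. We construct $V$ for which this is false.

Start with $V_0=0$, and suppose that a compactly supported $V_j$ has been chosen. Since $f\notin H^2$, the support of ${\cal F}_{V_j}f$ is unbounded. So there is $\lambda>j+1$ such that the compactly supported function $v=(1+V_jR_0^+(\lambda))^{-1}f$ has $\widehat v\not\equiv0$ on the circle of radius $\lambda$. Write $R_0=R_0^+(\lambda)$. For some $c\ne0$,
$$R_0v(x)=c|x|^{-1/2}e^{i\lambda|x|}\,\widehat v(\lambda x/|x|)+O(|x|^{-3/2}).$$

Fix $\xi$ with $|\xi|=\lambda$. Given $A\ge1$ and a large $r$, choose $r'$ so that $\int_r^{r'}W(\rho)\rho^{1/2}d\rho=A$. On the annulus $r<|x|<r'$, let $U$ be $W(|x|)$ times the sign of either the real or the imaginary part of $e^{-ix\cdot\xi}R_0v$. Set $U=0$ elsewhere. For one of the two choices,
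$$|{\cal F}(UR_0v)(\xi)|\gtrsim A,\qquad\|U\|_{\cal B}\lesssim A,\qquad\|UR_0v\|_{\cal B}\lesssim Ar^{-1/2}.$$
The constants do not depend on $A$ or $r$, and the second bound uses the monotonicity of $W$. With $V_{j+1}=V_j+U$ we have
$$(1+V_{j+1}R_0)^{-1}f=v-UR_0v+V_{j+1}R_0(1+V_{j+1}R_0)^{-1}UR_0v.$$
As $r\to\infty$, $\|\langle x\rangle^{5/4}U\|_\infty\to0$, so the inverse remains bounded on ${\cal B}$. The last term therefore has $L^1$ norm at most $C\|V_{j+1}\|_{\cal B}\|UR_0v\|_{\cal B}\lesssim A^2r^{-1/2}$.

Taking first $A$ and then $r$ large, we get $|{\cal F}_{V_{j+1}}f(\xi)|>j+1$. This function is continuous away from the origin, since $V_{j+1}$ has compact support. Hence
$$\|{\cal F}_{V_{j+1}}f\|_{L^2(D_j)}>j|D_j|^{1/2}$$
for some disc $D_j\subset\{|\xi|>j\}$. If the later annuli are placed far enough out, each of these inequalities persists for $V=\lim V_j$, by continuity in $V$. Thus ${\cal F}_Vf$ is not essentially bounded for large $|\xi|$.
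\eproof

{\it Proof of (b).} Take $0\le\eta\in C_0^\infty((0,1))$ with $\int\eta=1$, and set
$$V(x)=|x|^{-2}U(\log|x|),\qquad U(s)=-\sum_j\frac2{S_j}\eta(s-S_j).$$
If $S_j$ increases fast enough, then $\int|U|<1$ and $\int|V|w(|x|)dx<\infty$. In particular, $V\in L^1\cap L^\infty$ and $V$ tends to zero at infinity. By Theorem 1.1, $P_{ac}=1_{(0,\infty)}(G)$, so it suffices to contradict (3.14) and to show that ${\cal N}=\{0\}$.

In the variable $s=\log|x|$, radial solutions at energy $\lambda^2$ satisfy $u''=(U-\lambda^2e^{2s})u$. Let $u_\lambda$ be the solution equal to $J_0(\lambda e^s)$ for $s\le0$. After the first bump, $u_0$ is affine with nonzero slope.

Suppose that $u_0$ has slope $b\ne0$ after $j-1$ bumps. Add the bump at $S=S_j$, and ignore the later ones for the moment. The constants below may depend on the earlier bumps. On $[S,S+1]$ we have $u_0=bS+O(1)$. Hence for $s\ge S+1$,
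$$u_0(s)=b'(s-T),\qquad b'=-b+O(1/S),\qquad T=2S+O(1).$$
In particular $b'\neq0$ for large $S$.

Put $\mu=e^{-T}$ and let $\mu\le\lambda\le2\mu$. For $s\le S+1$, the term $\lambda^2e^{2s}$ is $O(e^{-2S})$. By the Volterra equation, $u_\lambda-u_0$ and its derivative are $O(e^{-S})$ there. For $s\ge S+1$ we have $u_\lambda=c_1J_0(\lambda e^s)+c_2Y_0(\lambda e^s)$. Near $s=S+1$,
$$J_0(\lambda e^s)=1+O(e^{-S}),\qquad Y_0(\lambda e^s)=\frac2\pi(s-T)+O(1),$$
and their derivatives in $s$ are $O(e^{-S})$ and $\frac2\pi+O(e^{-S})$. Matching at $s=S+1$ gives $|c_1|+|c_2|=O(1)$.

Let $f$ be the indicator function of $\{e^S<|x|<e^{S+1}\}$, normalized in $L^1$. The radial eigenfunction expansion gives
$$\|\Pi_\mu f\|_{L^2}^2=\frac1{2\pi}\int_\mu^{2\mu}\frac{|\int fu_\lambda\,dx|^2}{c_1^2+c_2^2}\,\lambda\,d\lambda\gtrsim\mu^2S^2.$$
Choose $S_j$ so large that $\|\Pi_\mu f\|_{L^2}^2>j\mu^2$ and $|u_0(S_j)|>j$. The later bumps can be made arbitrarily small in $L^\infty$. So the first inequality persists for $V$, as one sees by approximating $1_{(\mu^2,4\mu^2)}$ from below by continuous functions. Thus (3.14) fails.

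Finally, let $v(s)$ be the $m$-th angular Fourier coefficient of an element of ${\cal N}$. It is bounded and satisfies $v''=(m^2+U)v$. If $m=0$, it is a multiple of the unbounded function $u_0$, so it vanishes. If $m\neq0$, then $v=-(2|m|)^{-1}e^{-|m||\cdot|}*(Uv)$, and $\int|U|<1$ forces $v=0$. Hence ${\cal N}=\{0\}$.
\eproof

\end{document}
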